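# Linear extension operators for Sobolev spaces on arbitrary subsets of $\mathbb R^n$, with application to boundary integral equations on fractal screens

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the restrictions of Sobolev functions to an arbitrary subset of $\mathbb R^n$ admit a bounded linear extension operator, with norm bounded independently of the set. The result holds for every integer or fractional order and every $1<p<\infty$. It solves Whitney's linear extension problem for $W^{k,p}(\mathbb R^n)$ in the range $1<p\le n$, which the theorem of Fefferman, Israel and Luli leaves open. More generally, every closed subspace invariant under multiplication by test functions is complemented. The proof reduces the problem to one on weighted trees. The same reduction gives a preconditioner for the single-layer operator that is uniform over all pixellated planar screens.

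## 1 Introduction

Chandler-Wilde, Hewett and Moiola [4] developed a theory of the spaces $H^s(\Omega)$, $H^s_0(\Omega)$, $\widetilde H^s(\Omega)$ and $H^s_\Gamma$ for arbitrary open $\Omega$ and closed $\Gamma$, aimed at integral equations on fractal screens. Orthogonal projection is what frees their framework from geometry. It identifies $H^s(\Omega)$ with $(H^s_{\Omega^c})^\perp$, which gives a linear extension operator, and it realises each dual space inside $H^{-s}(\mathbb R^n)$. We show that bounded projections of this kind exist for every $1<p<\infty$.

This is the Sobolev form of Whitney's linear extension problem. Under geometric hypotheses there are classical solutions: for Lipschitz and $(\varepsilon,\delta)$ domains [18, 11], for $d$-sets [12], and for thick sets [16, 22]. For arbitrary sets, Fefferman [6] solved the problem in $C^k$. In Sobolev spaces with $p>n$ it was solved by Shvartsman [17] for $k=1$, by Israel [10] for $k=n=2$, and by Fefferman, Israel and Luli [7] for all integers $k$.

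To our knowledge, the range $1<p\le n$, $p\ne2$, has remained open even for $k=1$. There Tyulenev [21] obtained a linear extension from arbitrary compact sets with an arbitrarily small loss of integrability. Fefferman and Klartag [8] posed a model problem on weighted trees and solved it for radially symmetric binary trees. Carruth and Israel [3] related that problem to the case $k=n=2$, $p<2$. The lack of a trace theory for general sets is also an obstacle in applications; see [5].

### 1.1 Notation and basic definitions

Scalars are real or complex, and $1<p,q<\infty$. We write $Y=F^s_{p,q}(\mathbb R^n)$ for the Triebel–Lizorkin space. Thus $F^s_{p,2}=H^{s,p}$, which is $W^{s,p}$ for $s\in\mathbb N$, and $F^s_{p,p}$ is the Slobodeckij space for $0<s\notin\mathbb N$. As in [4], $Y(\Omega)$ is the space of restrictions to $\Omega$, with the quotient norm, and $Y_0(\Omega)$ is the closure of $\mathscr D(\Omega)$ in it.

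A closed subspace $X\subset Y$ is *local* if $\psi u\in X$ for all $u\in X$ and $\psi\in\mathscr D(\mathbb R^n)$. Examples are:

- the space $Y_\Gamma$ of elements supported in a closed set $\Gamma$;
- the closure $\widetilde Y(\Omega)$ of $\mathscr D(\Omega)$ in $Y$;
- for $s>0$ and any $E\subset\mathbb R^n$, the elements of $H^{s,p}$ whose quasicontinuous representatives vanish quasi-everywhere on $E$ [1, Chapter 6]. If $sp>n$, this means everywhere on $E$.

Constants in $\lesssim$ and $\approx$ never depend on the set, subspace, tree or weights under consideration.

### 1.2 Overview of main results

**Extension and complementation.** The main result, Theorem 5.2, states that for $s>0$ and every local $X\subset Y$, the quotient map has a linear right inverse
$$\mathcal E:Y/X\to Y,\qquad \|\mathcal E\|\le C(n,s,p,q).$$
Corollary 5.3 covers negative orders and gives the extension operators.

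**Trees.** In §3 we show that a class of $\ell^p$ minimisation problems on arbitrary weighted trees has near-minimisers depending linearly on the data (Theorem 3.1). Its scalar case answers the question of [8]. The induction borrows the idea, from [6, 7], of stopping when a polynomial of lower degree becomes available. Our stopping rule uses Wolff potentials [1, §4.5], and the pieces are joined by a version of Wannebo's absorption argument [23].

**From $\mathbb R^n$ to trees.** In §4 we unfold the B-spline refinement equation into a forest, in the spirit of averaging over random partitions [13]. We then remove the dependence on $q$. For porous sets this last step is classical [9, §13].

**Boundary integral equations.** For $p=q=2$ the existence of $\mathcal E$ is trivial, but the unfolding makes the quotient norm computable. In §6 this gives a preconditioner for the screen problems of [4].

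## 2 Preliminary results

### 2.1 Linear solvers

Let $D:\mathcal F\to\mathcal Z$ be linear, with $\mathcal F$ finite-dimensional and $\mathcal Z$ normed. A *solver with constant* $\kappa\ge1$ is a linear map $L:\mathcal Z\to\mathcal F$ such that
$$\|b-DLb\|\le\kappa\|b-DF\|\qquad(b\in\mathcal Z,\ F\in\mathcal F).$$
Let $\kappa(D)$ be the infimum of these constants.

By Auerbach's lemma, a seminorm $N$ on a finite-dimensional space admits a basis $(P_i)$, with coordinate functionals $\lambda_i$, such that
$$N(P_i)|\lambda_i(P)|\le N(P)\quad\text{for all }P.\tag{2.1}$$

**Lemma 2.1.**

(i) $\kappa(D)\le1+\dim\mathcal F$.

(ii) If $J$ is an isomorphism of normed spaces, then $\kappa(D)\le\|J\|\|J^{-1}\|\kappa(JD)$. The constant of an $\ell^p$ direct sum is at most the largest constant of a summand.

(iii) Let $D(x,y)=D_1x+D_2y$, and let $L_1$ be a solver for $D_1$ with constant $\kappa_1$. Then $\kappa(D)\le\kappa_1\kappa\big((I-D_1L_1)D_2\big)$. In particular, adding $d$ scalar unknowns multiplies $\kappa$ by at most $1+d$.

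*Proof.* By (2.1) and Hahn–Banach there is a projection onto $\operatorname{ran}D$ of norm at most $\dim\mathcal F$. This gives (i), and (ii) is immediate. For (iii), put $R=I-D_1L_1$ and let $L_2$ be a solver for $RD_2$. Take $y=L_2Rb$ and $x=L_1(b-D_2y)$. The residual is $R(b-D_2y)$, and $\|R(b-D_2y')\|\le\kappa_1\|b-D(x',y')\|$ for all $x',y'$. ∎

### 2.2 Trees

Trees are finite and rooted, with root $o$. We write $\hat v$ for the parent of $v$, and $T_v$ for $v$ together with its descendants. For $v\in T_u$, the path from $u$ to $v$ with $u$ omitted is $(u,v]$. A *path sum* is a sum along a descending path.

A *piece* is a connected set $R$ of vertices. Its *top* is its vertex nearest the root, and its *exits* form the set $\partial R=\{v\notin R:\hat v\in R\}$. A function $M\ge0$ is *superadditive* if $M_u\ge\sum_{\hat v=u}M_v$.

**Lemma 2.2.**

(i) If $M$ is superadditive and $\alpha\ge0$ has path sums at most $B$, then $\sum_{v\in T_u}\alpha_vM_v\le BM_u$.

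(ii) Let $a,M,G\ge0$ and $c>0$ be functions on $T_S\setminus\{S\}$. Suppose that $\sum_{v\in T_u}a_v\le M_u$ for all $u$, and that $(M/c)^{1/(p-1)}$ has path sums at most $B$. Then
$$\sum_va_v\Big(\sum_{u\in(S,v]}G_u\Big)^p\le B^{p-1}\sum_uc_uG_u^p.$$

*Proof.* Part (i) follows by induction from the leaves. For (ii), if $a_v>0$, Hölder's inequality bounds the $p$th power by $B^{p-1}\sum_{u\in(S,v]}c_uG_u^p/M_u$. Now interchange the sums. ∎

### 2.3 Graded matrices

Let $V=V_0\oplus\dots\oplus V_m$ be an orthogonal decomposition of a $d$-dimensional Hilbert space; some summands may be zero. The associated projections are $\pi_j$, $\pi_{<j}$, $\pi_{\ge j}$, and so on. Put $\Lambda=\sum_j2^{-j}\pi_j$. A linear map is *lowering* if it sends each $V_j$ into $\bigoplus_{i<j}V_i$, and *raising* if it sends each $V_j$ into $\bigoplus_{i>j}V_i$.

**Lemma 2.3.** Let $A$ be a product of $k$ maps of the form $\Lambda+U$, each with $U$ lowering and $\|U\|\le\delta\le1$. Then, with $C=C(m)$,
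$$\|\pi_{\ge j}A\|\le C2^{-jk},\qquad\|\pi_jA-2^{-jk}\pi_j\|\le C\delta2^{-jk}.$$

*Proof.* Use downward induction on $j$. If $A_k=(\Lambda+U)A_{k-1}$, then
$$2^{jk}\pi_jA_k-2^{j(k-1)}\pi_jA_{k-1}=2^{jk}\pi_jU\pi_{>j}A_{k-1}.$$
This has norm at most $C\delta2^{-k}$. Sum over $k$. ∎

The next lemma is a form of Levinson's theorem, cf. [2].

**Lemma 2.4.** There is $\delta_0=\delta_0(m,d)>0$ with the following property. On a tree let $A_v=\Lambda+U_v+B_v$, where $U_v$ is lowering, $\|U_v\|\le\delta_0$, and $\|B_v\|$ has path sums at most $\delta_0$. Then there are maps $G_v$ with $\|G_v^{\pm1}\|\le2$ such that each $G_v^{-1}A_vG_{\hat v}-\Lambda$ is lowering.

*Proof.* Each $M$ near $I$ has a block LU factorisation $M=\mathrm L(M)(I+U')$, with $U'$ lowering and $\mathrm L(M)$ block diagonal plus raising. The map $\mathrm L$ is smooth, and its derivative at $I$ deletes the lowering part.

Set $G_o=I$ and $G_v=\mathrm L(A_vG_{\hat v}\Lambda^{-1})$. Write $G_v=I+H^0_v+H^+_v$, with $H^0_v$ block diagonal and $H^+_v$ raising. If $H^+_{\hat v}$ and $B_v$ vanish, then $G_v=I+H^0_{\hat v}$. Expanding about this case gives, in Frobenius norms,
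$$G_v=I+H^0_{\hat v}+\Lambda H^+_{\hat v}\Lambda^{-1}+O\big((\delta_0+|G_{\hat v}-I|)|H^+_{\hat v}|+|B_v|\big).$$
Also $|\Lambda H^+\Lambda^{-1}|\le\frac12|H^+|$. So, for small $\delta_0$ and as long as $|G_{\hat v}-I|\le\delta_0^{1/2}$,
$$|H^+_v|\le\tfrac34|H^+_{\hat v}|+C|B_v|,\qquad|H^0_v-H^0_{\hat v}|\le|H^+_{\hat v}|+C|B_v|.$$
Summing along the path gives $|G_v-I|\le C\delta_0\le\delta_0^{1/2}$. Hence the construction continues to all vertices. ∎

## 3 Linear solvers on weighted trees

### 3.1 Main definitions

A *tree system* assigns to each $v\ne o$ a weight $c_v>0$ and a map $A_v=\Lambda+U_v$ with $U_v$ lowering. It also assigns to each vertex an *observation*, that is, a linear map $W_v$ from $V$ into some normed space.

For $F=(F_v)$ with $F_v\in V$, put
$$\nabla F_v=F_v-A_vF_{\hat v},\qquad DF=\big((\nabla F_v),(W_vF_v)\big).$$
The target space has the norm
$$\|(g,z)\|^p=\sum_{v\ne o}c_v|g_v|^p+\sum_v\|z_v\|^p.$$

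**Theorem 3.1.** If $\|U_v\|\le K_0$ for all $v$, then $\kappa(D)\le C(p,m,d,K_0)$.

The proof occupies the rest of this section. We use induction on $d$, the case $d=0$ being trivial. Conjugating by $\sum_jt^j\pi_j$ with $t$ large, we may assume $\|U_v\|\le\delta$. The small constants $\delta$ and $\varepsilon$ depend only on $p,m,d$ and are fixed in Lemma 3.3.

Define the energy below $v$, and the associated seminorm on $V$, by
$$\mathsf E_v(F)=\sum_{u\in T_v\setminus\{v\}}c_u|\nabla F_u|^p+\sum_{u\in T_v}\|W_uF_u\|^p,\qquad N_v(P)^p=\min_{F_v=P}\mathsf E_v(F).$$
For $0\le j\le m+1$ let
$$\sigma_j(v)=\min\{N_v(P):|\pi_{<j}P|=1\ge|\pi_{\ge j}P|\},$$
with $\min\emptyset=\infty$. Considering which of $|\pi_{<j}P|$ and $|\pi_{\ge j}P|$ is larger, we get
$$a|P|\le2N_v(P)+2a|\pi_{\ge j}P|\qquad\text{for all }P\text{ and all finite }a\in[0,\sigma_j(v)].\tag{3.1}$$

### 3.2 Layers

Let $S$ be a vertex and $i$ an index with $\sigma:=\sigma_i(S)<\infty$. We construct a piece with top $S$, the *layer started from* $(S,i)$.

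Choose $P$ attaining $\sigma_i(S)$, and $j<i$ with $|\pi_jP|\ge(m+1)^{-1/2}$. Choose $\phi$ on $T_S$ with $\phi_S=P$ and $\mathsf E_S(\phi)=\sigma^p$. If $v$ lies $k$ levels below $S$, put $r_v=2^{-jk}$. For $v\ne S$ put
$$\tilde c_v=c_vr_v^p,\qquad\mu_v=c_v|\nabla\phi_v|^p+\mathsf E_v(\phi),\qquad\theta_v=(\mu_v/\tilde c_v)^{1/(p-1)}.$$
Then $\mu$ is superadditive and $\sum_{\hat v=S}\mu_v\le\sigma^p$. Let
$$t_v=\sum_{u\in(S,v]}\big(\theta_u+|\nabla\phi_u|/r_u\big),\qquad R^0=\{v\in T_S:t_v<\varepsilon\}.$$

Let $\eta$ minimise $\sum\tilde c_v|\eta_v-\eta_{\hat v}|^p$ among real functions on $T_S$ with $\eta_S=1$ and $\eta=0$ off $R^0$. Testing with $(1-t/\varepsilon)_+$ and using Lemma 2.2(i), the minimum is
$$\lesssim\sum_{\hat v\in R^0}\big(\mu_v\min(1,\theta_v)+c_v|\nabla\phi_v|^p\big)\lesssim\sigma^p.$$

The positive part of the running minimum of $\eta$ is admissible and has no larger increments. By uniqueness, $\eta'_v:=\eta_{\hat v}-\eta_v$ is therefore nonnegative, with path sums at most $1$. Put $I_v=\tilde c_v(\eta'_v)^{p-1}$. The Euler–Lagrange equation reads $I_u=\sum_{\hat v=u}I_v$ for $u\in R^0\setminus\{S\}$. Summation by parts shows that $\sum_{\hat v=S}I_v$ equals the minimum.

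It follows that $M_v:=I_v+\mu_v1_{R^0}(v)$ is superadditive, and
$$\sum_{\hat v=S}M_v\lesssim\sigma^p,\qquad(M/\tilde c)^{1/(p-1)}\text{ has path sums}\lesssim1.\tag{3.2}$$

Call $v\ne S$ a *switch* if $\sigma_j(v)^pr_v^p\le M_v$. The layer is
$$R=\{v\in R^0:(S,v]\text{ contains no switch}\}.$$

**Lemma 3.2.** For every $F$,
$$\sum_{\substack{\hat v\in R\\v\text{ not a switch}}}c_v(\eta'_v)^p|F_v|^p+\sum_{\substack{\hat v\in R\\v\text{ a switch}}}\sigma_j(v)^p|F_v|^p\lesssim\mathsf E_S(F)+\sigma^p|F_S|^p.$$

*Proof.* By Lemma 2.3, $|\pi_{\ge j}F_v|\lesssim r_vy_v$, where
$$y_v=|F_S|+\sum_{u\in(S,v]}|\nabla F_u|/r_u.$$
For $\hat v\in R$, put $\alpha_v=1$ if $v$ is a switch and $\alpha_v=\eta'_v$ otherwise. Put $\alpha_v=0$ elsewhere. The path sums of $\alpha$ are at most $2$.

Let $a_v=\min(\sigma_j(v),M_v^{1/p}/r_v)$. The left-hand side is at most $\sum\alpha_va_v^p|F_v|^p$. By (3.1) this is
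$$\lesssim\sum\alpha_v\mathsf E_v(F)+\sum\alpha_vM_vy_v^p.$$
Lemma 2.2(i) bounds the first sum by $2\mathsf E_S(F)$. Both parts of that lemma, with (3.2), bound the second by a multiple of $\sigma^p|F_S|^p+\sum\tilde c_u|\nabla F_u|^p/r_u^p$. ∎

On a layer, $\phi$ can be used to eliminate one component of the unknown.

**Lemma 3.3.** Give $R$ any observations $W'_v$ satisfying
$$\|W'_v\phi_v\|^p\le K_1\Big(\|W_v\phi_v\|^p+\sum_{u\in\partial R,\ \hat u=v}\mu_u\Big).$$
The resulting system $D_R$ on $R$, restricted to $F_S=0$, has $\kappa(D_R)\le C(p,m,d,K_1)$.

*Proof.* In this proof $C$ is independent of $\varepsilon$, $\delta$ and $K_1$. Let $\lambda=\langle\cdot,\pi_jP\rangle/|\pi_jP|^2$.

Express $\phi_v$ in terms of $P$ and the $\nabla\phi_u$, and apply Lemma 2.3. On $R$ this gives
$$|\lambda(\phi_v)/r_v-1|\le C(\delta+\varepsilon)\le\tfrac12,\qquad|\pi_{\ge j}\phi_v|\le Cr_v.$$
With $k_v$ the depth below $S$, it also gives
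$$\frac{|\pi_{>j}\phi_v|}{r_v}\le C2^{-k_v}+C\sum_{u\in(S,v]}2^{k_u-k_v}\frac{|\nabla\phi_u|}{r_u}.$$
A vertex $v\in R\setminus\{S\}$ is not a switch, so $N_v(\phi_v)<\sigma_j(v)r_v$. Then (3.1) gives $|\phi_v|\le Cr_v$. Thus $\psi_v:=\phi_v/\lambda(\phi_v)$ satisfies, on $R$,
$$|\psi_v|\le C,\qquad|\pi_{>j}\psi_v|\text{ has path sums at most }C.\tag{3.3}$$

Given $g$, let $F$ solve $\nabla F=g$ and $F_S=0$. Write
$$F_v=F'_v+\zeta_v\phi_v,\qquad F'_v\in V':=\ker\lambda.$$
Then $\zeta$ is linear in $g$, and $|\zeta_v|\le C\sum_{u\in(S,v]}|g_u|/r_u$. For $v\in R$ put
$$a_v=\|W_v\phi_v\|^p+\sum_{u\in\partial R,\ \hat u=v}\mu_u+\sum_{u\in R,\ \hat u=v}c_u|\nabla\phi_u|^p.$$
The sum of $a$ over $T_u\cap R$ is at most $\mu_u$. Lemma 2.2(ii), applied with $\mu1_R$ and $\tilde c$, yields
$$\sum_{v\in R}a_v|\zeta_v|^p\le C\varepsilon^{p-1}\sum c_u|g_u|^p.$$
Consider the map
$$J(g,z)=\big((g_v-\zeta_{\hat v}\nabla\phi_v),\ (z_v-\zeta_vW'_v\phi_v)\big).$$
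For small $\varepsilon$ its first component is within $\frac12$ of the identity. So $J$ is an isomorphism, with $\|J^{\pm1}\|$ bounded in terms of $p,m,d,K_1$. Direct substitution gives
$$JD_RF=\big((F'_v-A_vF'_{\hat v}+(\zeta_v-\zeta_{\hat v})\phi_v),\ (W'_vF'_v)\big).$$

Let $\Pi_v=I-\psi_v\lambda$. By (3.3), the maps $g\mapsto(\Pi_vg,\lambda(g))$ and their inverses are uniformly bounded. The $\lambda$-components of $JD_RF$ can be prescribed freely through $\zeta$, whatever $F'$ is. It therefore suffices to solve the system on $V'$ with observations $W'_v$ and maps
$$\Pi_vA_v|_{V'}=\Lambda+\big(I-(\pi_{\le j}\psi_v)\lambda\big)U_v-(\pi_{>j}\psi_v)\lambda U_v.$$

The space $V'$ is graded and has dimension $d-1$. The middle term maps into $V'$ and has norm at most $C\delta$. It is lowering, because $\lambda U_v$ vanishes on $V_0\oplus\dots\oplus V_j$. By (3.3), the norms of the last term have path sums at most $C\delta$. For small $\delta$, Lemma 2.4 converts this into a tree system.

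Since $F'_S=0$, that system is a direct sum over the children of $S$, each edge from $S$ becoming an observation. The induction hypothesis applies. ∎

### 3.3 Generations

For a piece $G$ with top $S$, let $D^G$ be the system on $G\cup\partial G$ in which the observation at each exit $v$ is replaced by the quotient map onto $(V/\ker N_v,N_v)$. Minimising below the exits shows that
$$N_S(F_S)^p\le\|D^GF\|^p\le\mathsf E_S(F).\tag{3.4}$$

**Proposition 3.4.** For every vertex $S$ there are a piece $G=G(S)$ with top $S$ and a function $\chi=\chi^S:T_S\to[0,1]$, equal to $1$ at $S$ and to $0$ off $G$, such that:

(i) $\displaystyle\sum_{v\in T_S\setminus\{S\}}c_v|\chi_v-\chi_{\hat v}|^p|F_v|^p\lesssim\mathsf E_S(F)$ for all $F$;

(ii) $\kappa(D^G)\lesssim1$.

*Proof.* Start a layer from $(S,m+1)$. Whenever an exit $v$ of a layer with index $j$ is a switch, start a new layer from $(v,j)$. The index strictly decreases, so a path meets at most $m+1$ layers. Let $G$ be their union.

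Put $\chi=\eta$ on the first layer. On a layer started at a switch $v$, let $\chi$ be $\chi_{\hat v}$ times that layer's $\eta$. Then $\chi$ does not change across a switch, and its other increments are at most $\eta'_v$.

For the first layer, $\sigma^p|F_S|^p\le N_S(F_S)^p\le\mathsf E_S(F)$. For each later layer, the corresponding term is controlled by the second sum in Lemma 3.2 for the preceding layer. Exits of a layer have disjoint subtrees. So at most $m+1$ rounds of Lemma 3.2 prove (i).

For (ii), we claim that the part of $D^G$ in $T_u$, restricted to $F_u=0$, has bounded $\kappa$ whenever $u$ is an exit of $G$ or the top of a layer. This is trivial for exits of $G$.

Suppose it holds at all exits $u$ of a layer $R$. Include the unknown $F_u$ and the edge above $u$, with $F_{\hat u}=0$. By Lemma 2.1 this block still has bounded $\kappa$. Eliminate all these blocks by Lemma 2.1(iii). What remains is a system on $R$ with an extra observation at $\hat u$ for each exit $u$. At $P'\in V$, the $p$th power of the norm of that observation is
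$$\lesssim\min_F\big(c_u|F_u-A_uP'|^p+\mathsf E_u(F)\big).$$
For $P'=\phi_{\hat u}$ this minimum is at most $\mu_u$. Lemma 3.3 now proves the claim at the top of $R$.

After at most $m+1$ rounds we reach $S$. Adding the unknown $F_S$ proves (ii). ∎

### 3.4 Proof of Theorem 3.1

Partition the tree into the piece $G(o)$, the pieces $G(S)$ at its exits, and so on. Below, $S$ and $S'$ range over the tops of these *generations*. For scalar $\omega$ we use the identity
$$\nabla(\omega F)_v=\omega_{\hat v}\nabla F_v+(\omega_v-\omega_{\hat v})F_v.\tag{3.5}$$

*Step 1: exponential localisation.* Fix $S$. For data $b$, let $e_i(b)$ be the part of $\|b\|^p$ belonging to the generations $i$ steps below $G(S)$. An edge belongs to the generation containing its upper end. For fixed $F$, write $e_i=e_i(DF)$, and let $h_i$ be the sum of the left-hand sides of Proposition 3.4(i) over the same generations.

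Let $\frac12\le\rho<1$. On each generation $G(S')$ lying $i$ steps below $G(S)$, put $\omega=\rho^i(\rho+(1-\rho)\chi^{S'})$. Then $\omega_S=1$, and $\omega\ge\frac12$ on $G(S)\cup\partial G(S)$. Proposition 3.4(i) applied to $\omega F$, together with (3.5), gives
$$N_S(F_S)^p+h_0\le C\mathsf E_S(\omega F)\le C\sum_{i\ge0}\rho^{pi}\big(e_i+(1-\rho)^ph_i\big),\tag{3.6}$$
with $C$ independent of $\rho$.

Apply (3.6) at all tops $k$ steps below $S$, multiply by $\rho^k$, and sum over $k$. Since $\sum_l\rho^{(p-1)l}\le C/(1-\rho)$, we get
$$\sum\rho^kh_k\le\frac C{1-\rho}\sum\rho^ie_i+C(1-\rho)^{p-1}\sum\rho^ih_i.$$
Fix $\rho$ so close to $1$ that the last term is absorbed. Then (3.6) yields
$$N_S(F_S)\lesssim\|DF\|_S,\qquad\text{where }\|b\|_S^p:=\sum_i\rho^ie_i(b).\tag{3.7}$$
Moreover $\sum_S\|b\|_S^p\le(1-\rho)^{-1}\|b\|^p$.

*Step 2: linear estimates at the tops.* Take a basis (2.1) for $N_S$. If $N_S(P_i)>0$, then by (3.7) the functional $DF\mapsto\lambda_i(F_S)$ is well defined and dominated by $C\|\cdot\|_S/N_S(P_i)$. Extend these functionals by Hahn–Banach. We obtain a linear map $\xi_S$ from data to $V$ with
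$$N_S(\xi_Sb-F_S)\lesssim\|b-DF\|_S\qquad\text{for all }b,F.$$

*Step 3: patching.* Given $b$, apply a solver for $D^{G(S)}$ to the data $b$ on that generation and $\xi_{S'}b$ at its exits $S'$. Call the result $F^S$. For any $F$, put $\Delta=\|b-DF\|^p$. By Proposition 3.4(ii) and Step 2,
$$\sum_S\|D^{G(S)}(F^S-F)\|^p\lesssim\Delta.\tag{3.8}$$
For $S'\in\partial G(S)$ put $y_{S'}=F^S_{S'}-F^{S'}_{S'}$, and put $y_o=0$. By (3.4) and (3.8), $\sum_SN_S(y_S)^p\lesssim\Delta$.

Extend each vector of the basis (2.1) to $T_S$ with least energy. This defines a linear map $\Phi_S$ with $(\Phi_SP)_S=P$ and $\mathsf E_S(\Phi_SP)\le d^pN_S(P)^p$. Set
$$F^*=F^S+\chi^S\Phi_Sy_S\quad\text{on }G(S).$$
This depends linearly on $b$. By the choice of $y_{S'}$, the same formula holds at the exits of $G(S)$.

Finally, (3.5) and Proposition 3.4(i) give $\mathsf E_S(\chi^S\Phi_Sy_S)\lesssim N_S(y_S)^p$. With (3.8), this shows $\|D(F^*-F)\|^p\lesssim\Delta$. Hence $\|b-DF^*\|^p\lesssim\Delta$. ∎

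**Remark 3.5.** Take $m=0$ and $d=1$, with $W_x=c_x^{1/p}$ at each leaf $x$ and no other observations. For leaf values $f$, solve with data $(0,(c_x^{1/p}f_x))$, and then overwrite the leaf values by $f$. This is a linear extension from the leaves whose $p$-energy is within a factor $C(p)$ of the minimum. It settles the problem of [8] for all finite weighted trees.

## 4 Polynomial fields on chains of cubes

### 4.1 Unfolding the refinement equation

Fix $s>0$, and put $m=\lfloor s\rfloor$ and $\ell=m+2$. Let $\mathcal P$ be the polynomials of degree at most $m$. Let $\varphi$ be the tensor product of centred cardinal B-splines of order $2\ell$, with support $[-\ell,\ell]^n$.

Let $\mathcal Q_k$ consist of the cubes $Q=x_Q+2^{-k}[-\ell,\ell]^n$ with $x_Q\in2^{-k}\mathbb Z^n$. Put $\varphi_Q=\varphi(2^k(\cdot-x_Q))$ and $|P|_Q=\sup_Q|P|$. At each level the $\varphi_Q$ form a partition of unity. The refinement equation reads
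$$\varphi_Q=\sum_{Q'\in\mathcal Q_{k+1}}a(Q',Q)\varphi_{Q'},\qquad\sum_{Q\in\mathcal Q_k}a(Q',Q)=1.\tag{4.1}$$
The coefficients are products of normalised binomial coefficients. They satisfy $a(Q',Q)\approx1$ if $Q'\subset Q$ and vanish otherwise.

Fix a depth $K\ge1$. Consider the forest whose vertices are the chains
$$v=(Q_0\supset\dots\supset Q_k),\qquad Q_i\in\mathcal Q_i,\quad k\le K.$$
The parent of a chain is obtained by deleting its last cube. Write $k_v=k$, $Q_v=Q_k$ and $|\cdot|_v=|\cdot|_{Q_v}$, and put
$$\mathsf p_v=\prod_{i=1}^ka(Q_i,Q_{i-1}),\qquad\psi_v=\mathsf p_v\varphi_{Q_v},\qquad\nu_v=\int\psi_v=2^{-nk}\mathsf p_v,\qquad c_v=2^{spk}\nu_v.$$
By (4.1),
$$\sum_{Q_v=Q}\mathsf p_v=1,\qquad\psi_u=\sum_{\hat v=u}\psi_v,\qquad\nu_u=\sum_{\hat v=u}\nu_v.$$
Each vertex has boundedly many children, and $\nu_v\approx\nu_{\hat v}$. The letter $x$ denotes a leaf.

A *field* assigns $F_v\in\mathcal P$ to each vertex. Put $\nabla F_v=F_v-F_{\hat v}$, with $\nabla F_o=F_o$ at each root. Define
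$$\|g\|_{f_q}^p=\sum_x\nu_x\Big(\sum_{v:\,x\in T_v}(2^{sk_v}|g_v|_v)^q\Big)^{p/q},$$
also for $q=1$ and, with a supremum, for $q=\infty$.

In the rescaled coordinates of each cube, passing from a parent to a child is the map $P(y)\mapsto P((y+i)/2)$ with $|i|_\infty\le\ell$. For the grading by degree, this is $\Lambda$ plus a bounded lowering map. Thus Theorem 3.1 applies to each tree of the forest, with any weights, the root increment being counted as an observation.

### 4.2 A solver for the Triebel–Lizorkin norm

**Proposition 4.1.** Let $W_x$ be observations at the leaves such that
$$\|W_xP\|\le C_0|P|_x\|W_x1\|\qquad(P\in\mathcal P).\tag{4.2}$$
There is a linear map from data $(b_x)$ to leaf values $(F^*_x)$ with the following property. For every field $F$, there is a field $F^{**}$ with leaf values $F^*_x$ such that
$$\|\nabla F^{**}\|_{f_q}^p+\sum_x\|b_x-W_xF^*_x\|^p\lesssim\Delta:=\|\nabla F\|_{f_q}^p+\sum_x\|b_x-W_xF_x\|^p.$$

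For $q=p$ this is immediate from Theorem 3.1. In general we apply that theorem with modified weights.

*Proof.* It suffices to treat one tree. Call $a\ge0$ *Carleson* if $\sum_{v\in T_u}a_v\nu_v\lesssim\nu_u$ for all $u$. Call a set Carleson if its indicator function is. We use two standard facts:
$$\sum a_vc_v|g_v|_v^p\lesssim\|g\|_{f_\infty}^p\quad\text{if }a\text{ is Carleson},\tag{4.3}$$
$$\|g\|_{f_1}^p\lesssim\sum c_v|g_v|_v^p\quad\text{if }g\text{ is supported in a Carleson set}.\tag{4.4}$$
The first follows by considering the maximal vertices of each level set. The second follows from the first by duality and Doob's inequality. We also use
$$(a+b)^p\le(1+t)a^p+Ct^{1-p}b^p\qquad(a,b\ge0,\ 0<t\le1).\tag{4.5}$$

*Step 1: light and heavy vertices.* Work upwards from the leaves. Put $M^+_x=\|W_x1\|^p$ at leaves and $M^+_u=\sum_{\hat v=u}M_v$ elsewhere. Define $\theta_u\in[0,1)$ and $M_u$ by
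$$M_u=(1-\theta_u)M_u^+=c_u\theta_u^{p-1}.$$
Let $\rho=2^{-s}$ and $\varepsilon=(1-\rho)/2$. Call $v$ *heavy* if $\theta_v\ge\varepsilon$, and *light* otherwise. Working downwards, put
$$\bar\theta_o=\varepsilon,\qquad\bar\theta_v=\max\big(\min(\theta_v,\varepsilon),\rho\bar\theta_{\hat v}\big),\qquad w_v=\big(\min(\theta_v,\varepsilon)/\bar\theta_v\big)^{p-1}.$$
Then $w\le1$, with equality at heavy vertices. A light vertex with $w_v=1$ is a *peak*. The other light non-root vertices are *idle*.

Let $\delta_u=\nu_uw_u-\sum_{\hat v=u}\nu_vw_v$. For light $u$, the definitions give
$$\sum_{\hat v=u}\nu_vw_v\le\rho^{1-p}2^{-sp}(1-\theta_u)^{-1}\nu_uw_u\le\frac\rho{1-\varepsilon}\nu_uw_u,$$
so $\delta_u\gtrsim\nu_uw_u$. For heavy $u$ we have $\delta_u=\sum_{\hat v=u}\nu_v(1-w_v)\ge0$. By telescoping, $\sum_{v\in T_u}\delta_v\le\nu_u$.

Hence $w1_{\rm light}$ is Carleson, and so is the set of peaks. So too is the set $\mathcal B$ consisting of the root, the leaves, and the vertices whose type (light or heavy) differs from their parent's. Indeed, the heavy children of a light $u$ have total measure at most $\nu_uw_u$. For a light child $v$ of a heavy vertex, write $\nu_v=\nu_v(1-w_v)+\nu_vw_v$.

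For fixed $L$, the set $\mathcal B_L$ of vertices within graph distance $L$ of $\mathcal B$ is also Carleson, because degrees are bounded and $\nu_v\approx\nu_{\hat v}$. We fix $L\ge1$ in Step 4.

*Step 2: removing idle increments.* Let $B=3\rho/(1-\rho)$. Put $\beta_v=1$ at the root and at heavy vertices, and $\beta_v=0$ at idle vertices. At peaks put $\beta_v=1-\exp(-(B+4)\theta_v/p)$. With $g=\nabla F$, define
$$e_o=0,\qquad e_v=(1-\beta_v)(e_{\hat v}+g_v),\qquad F'=F-e.$$
Then $g':=\nabla F'$ satisfies $g'_v=\beta_v(e_{\hat v}+g_v)$, and so vanishes at idle vertices. Let $\mathcal L$ be the set of non-root vertices that are light or have a light parent. Off $\mathcal L$ we have $e=0$ and $g'=g$.

Put $\Psi_v=M_v^+\exp(B\bar\theta_v)|e_v|_v^p$. We claim that, for a small constant $\gamma>0$ and all $v\in\mathcal L$,
$$\Psi_v+\gamma c_v|g'_v|_v^p\le M_v\exp(B\bar\theta_{\hat v})|e_{\hat v}|_{\hat v}^p+Cw_vc_v|g_v|_v^p.\tag{4.6}$$
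For heavy $v$ this holds because $\Psi_v=0$ and $c_v\lesssim M_v$. For light $v$, (4.5) with $t=\bar\theta_v$ gives
$$M_v^+|e_{\hat v}+g_v|_v^p\le\exp(3\bar\theta_v)M_v|e_{\hat v}|_{\hat v}^p+Cw_vc_v|g_v|_v^p.$$
If $v$ is idle, (4.6) follows from $(B+3)\bar\theta_v=B\bar\theta_{\hat v}$. If $v$ is a peak, then $c_v\beta_v^p\lesssim\theta_vM_v^+$. The left-hand side of (4.6) is then at most
$$\big(\exp(-4\theta_v)+C\gamma\theta_v\big)M_v^+|e_{\hat v}+g_v|_v^p,$$
and the bracket is at most $\exp(-3\theta_v)$ for small $\gamma$. This proves the claim.

Summing (4.6) over $\mathcal L$, the terms $\Psi_v$ at non-leaves cancel. By (4.2) and (4.3),
$$\sum_x\|W_xe_x\|^p+\sum_{v\in\mathcal L}c_v|g'_v|_v^p\lesssim\Delta.\tag{4.7}$$
Within $\mathcal L$, $g'$ is supported on the peaks and $\mathcal B$. So (4.4) gives $\|g'\|_{f_q}^p\lesssim\Delta$.

*Step 3: the linear map.* Define weights $\tilde w$ as follows:

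- $\tilde w_v=(K+1)^{p-1}$ at idle vertices;
- $\tilde w_v=(1-\varepsilon/4)\tilde w_{\hat v}$ at heavy vertices outside $\mathcal B_{L+1}$;
- $\tilde w_v=1$ elsewhere.

Summing a geometric series below each vertex of $\mathcal B_{L+1}$ shows that $\tilde w$ is Carleson on the non-idle vertices.

Let $F^*$ be given by Theorem 3.1 with weights $\tilde w_vc_v$, leaf data $b_x$, and all other data zero. It is linear in $b$ and independent of $F$. Compare it with $F'$, using (4.3) and (4.7). The field $Z=F^*-F'$ then satisfies
$$\sum\tilde w_vc_v|\nabla Z_v|_v^p+\sum_x\|W_xZ_x\|^p\lesssim\Delta.\tag{4.8}$$
In particular, the required bound on $b_x-W_xF^*_x$ holds.

*Step 4: a Hardy inequality.* Define seminorms on $\mathcal P$ by $n_x^+(P)=\|W_xP\|$ at leaves, $(n_u^+)^p=\sum_{\hat v=u}n_v^p$ elsewhere, and $n_u^p=(1-\theta_u)(n_u^+)^p$. Then
$$n_v(1)^p=M_v,\qquad n_v(P)\le C_0M_v^{1/p}|P|_v.$$
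By (4.5) with $t=\theta_v/2$, and trivially if $\theta_v=0$,
$$n_v(Z_{\hat v})^p\le(1-\theta_v/2)\,n_v^+(Z_v)^p+Cc_v|\nabla Z_v|_v^p.$$

Let $w'=\min(1,\tilde w)$. Then $w'_{\hat v}\le w'_v$ for light $v$, and $w'_{\hat v}\le w'_v/(1-\varepsilon/4)$ for heavy $v$. Multiply the last inequality by $w'_{\hat v}$ and sum over $v\ne o$. The left side becomes the sum of $w'_un_u^+(Z_u)^p$ over non-leaves. Cancelling and using (4.8),
$$\sum_{v\ne o\text{ heavy}}\tilde w_vn_v(Z_v)^p\lesssim\Delta.\tag{4.9}$$

Call $u$ *solid* if it is heavy and not in $\mathcal B_L$. All descendants of a solid $u$ within $L$ levels are heavy. If $v$ is $L$ levels below $u$, Markov's inequality for polynomials gives
$$|P(x_{Q_v})|\le M_v^{-1/p}n_v(P)+C2^{-L}|P|_u.$$
These centres $x_{Q_v}$ are $C2^{-L}$-dense in $Q_u$, relative to its size. For a large fixed $L$ we conclude that
$$|P|_u\le2\max_vM_v^{-1/p}n_v(P).$$
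Here $M_v\gtrsim c_u$, and $\tilde w\gtrsim\tilde w_u$ on $(u,v]$. Take $P=Z_u$, and write it as $Z_v$ minus the increments on $(u,v]$. Each vertex is used for boundedly many $u$, so (4.8) and (4.9) give
$$\sum_{u\text{ solid}}\tilde w_uc_u|Z_u|_u^p\lesssim\Delta.\tag{4.10}$$

*Step 5: conclusion.* Let $Z'=0$ at solid vertices and $Z'=Z$ elsewhere. The leaf values are unchanged.

At idle vertices $\nabla Z'=\nabla Z$. A path has $K+1$ vertices, so Hölder's inequality and (4.8) bound this part of $\nabla Z'$ in $f_1$. The remaining increments are supported on the peaks and $\mathcal B_{L+1}$, where $\tilde w=1$. Every solid vertex adjacent to a non-solid one lies in $\mathcal B_{L+1}$. Thus (4.4), (4.8) and (4.10) give $\|\nabla Z'\|_{f_1}^p\lesssim\Delta$. Take $F^{**}=F'+Z'$. ∎

## 5 Sobolev spaces

### 5.1 Standard properties

Let $s>0$ and $Y=F^s_{p,q}(\mathbb R^n)$. Let $\operatorname{osc}_ku(y)$ be the infimum, over $P\in\mathcal P$, of the mean of $|u-P|$ on $B_{2^{-k}}(y)$. Put
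$$\mathcal Gu=\Big(\sum_{k\in\mathbb Z}(2^{ks}\operatorname{osc}_ku)^q\Big)^{1/q},\qquad\|u\|_{(K)}=2^{Ks}\|u\|_{L^p}+\|\mathcal Gu\|_{L^p}.$$
We use four known facts.

(S1) $\|\cdot\|_{(0)}$ is an equivalent norm on $Y$ [19, §3.5.1]. The terms with $k<0$ are controlled by the maximal function.

(S2) $\|\psi u\|_Y\lesssim\|\psi\|_{C^{m+1}}\|u\|_Y$ [19, §4.2.2].

(S3) $\sum_{Q\in\mathcal Q_0}\|\varphi_Qu\|_Y^p\lesssim\|u\|_Y^p$. Conversely, $\|\sum_{Q\in\mathcal Q_0}h_Q\|_Y^p\lesssim\sum\|h_Q\|_Y^p$ if $\operatorname{supp}h_Q\subset2Q$. This is the localisation principle [19, §2.4.7] combined with (S2).

(S4) For $g_Q\in\mathcal P$, the atomic decomposition theorem [20, Theorem 13.8] gives
$$\Big\|\sum_{k\ge0}\sum_{Q\in\mathcal Q_k}\varphi_Qg_Q\Big\|_Y\lesssim\Big\|\Big(\sum_{k,Q}(2^{ks}|g_Q|_Q\varphi_Q)^q\Big)^{1/q}\Big\|_{L^p}.$$

Since $\|u(2^K\cdot)\|_{(K)}=2^{K(s-n/p)}\|u\|_{(0)}$, the dilated forms of (S2)–(S4) hold for $\|\cdot\|_{(K)}$, uniformly in $K$.

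Let $P_Qu$ be the $L^2(Q)$ projection of $u$ onto $\mathcal P$, which makes sense for $u\in L^1(Q)$. We pass between functions and fields by
$$(F^u)_v=P_{Q_v}u,\qquad\Sigma F=\sum_x\psi_xF_x.$$
Note that $\Sigma F$ depends only on the leaf values.

**Lemma 5.1.** Uniformly in $K$:

(i) $\|\nabla F^u\|_{f_q}\lesssim\|u\|_Y$;

(ii) $\|\Sigma F\|_Y\lesssim\|\nabla F\|_{f_q}$;

(iii) $\sum_{Q\in\mathcal Q_K}\|\varphi_Q(u-P_Qu)\|_{(K)}^p\lesssim\|u\|_Y^p$.

*Proof.* The map $P_Q$ reproduces polynomials, and $|P_Qu|_Q$ is bounded by a multiple of the mean of $|u|$ on $Q$. So, if $Q\in\mathcal Q_k$ meets $Q'\in\mathcal Q_k\cup\mathcal Q_{k-1}$, then for a fixed $k_0$
$$|P_Qu-P_{Q'}u|_Q\lesssim\operatorname{osc}_{k-k_0}u(y)\qquad(y\in Q).\tag{5.1}$$
For a field $F$, let $G_x$ be the $\ell^q$ norm of $(2^{sk_v}|\nabla F_v|_v)$ along the path to $x$.

(i) For $F=F^u$ and $y\in Q_x$, (5.1) gives $G_x\lesssim\mathcal Gu(y)+\mathcal Mu(y)$, where $\mathcal M$ is the maximal function. Raise this to the power $p$, integrate against $\psi_x$, and use $\sum\psi_x=1$.

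(ii) We have $\Sigma F=\sum_v\psi_v\nabla F_v=\sum_Q\varphi_Qg_Q$, where $g_Q=\sum_{Q_v=Q}\mathsf p_v\nabla F_v$. By Minkowski's inequality,
$$\Big(\sum_{k,Q}(2^{ks}|g_Q|_Q\varphi_Q)^q\Big)^{1/q}\le\Big(\sum_k\Big(\sum_{k_v=k}2^{ks}|\nabla F_v|_v\psi_v\Big)^q\Big)^{1/q}\le\sum_x\psi_xG_x.$$
Apply Jensen's inequality and (S4).

(iii) Put $u_k=\sum_{Q\in\mathcal Q_k}\varphi_QP_Qu$, so that $u_k\to u$ in $L^p$. By (4.1),
$$u_k-u_{k-1}=\sum_{Q'\in\mathcal Q_k}\varphi_{Q'}\sum_Qa(Q',Q)(P_{Q'}u-P_Qu).$$
Hence (5.1) and the dilated (S4) give $\|u-u_K\|_{(K)}\lesssim\|\mathcal Gu\|_{L^p}$. Now write
$$\varphi_Q(u-P_Qu)=\varphi_Q(u-u_K)+\varphi_Q\sum_{Q'\in\mathcal Q_K}\varphi_{Q'}(P_{Q'}u-P_Qu).$$
The first terms are summed by the dilated (S3). By (5.1), the $p$th power of the norm of the second term is $\lesssim\int_Q(\mathcal Gu)^p$. ∎

### 5.2 The extension theorem

**Theorem 5.2.** Let $s>0$ and $1<p,q<\infty$, and let $X$ be a local subspace of $Y=F^s_{p,q}(\mathbb R^n)$. Then the quotient map $u\mapsto[u]$ has a linear right inverse $\mathcal E:Y/X\to Y$ with $\|\mathcal E\|\le C(n,s,p,q)$.

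*Proof.* By (S2) and mollification, $X$ is invariant under multiplication by compactly supported $C^{m+1}$ functions. Fix $K$, and give $Y/X$ the quotient norm of $\|\cdot\|_{(K)}$. For $f=[u]$ put
$$W_xP=\mathsf p_x^{1/p}[\varphi_{Q_x}P],\qquad b_x=\mathsf p_x^{1/p}[\varphi_{Q_x}u].$$
The data depend only on $f$, and they depend on it linearly.

Let $\zeta_Q$ be a rescaled smooth cut-off, equal to $1$ on $Q$ and supported in $2Q$. Multiplication by $\zeta_QP$ preserves $X$ and has norm $\lesssim|P|_Q$ for $\|\cdot\|_{(K)}$. So (4.2) holds with a uniform $C_0$.

Let $(F^*_x)$ be given by Proposition 4.1, and put $\mathcal E_Kf=\Sigma F^*$. Use the comparison field $F^u$. Lemma 5.1(i) and (iii) give $\Delta\lesssim\|u\|_Y^p$, and then Lemma 5.1(ii) gives
$$\|\mathcal E_Kf\|_Y=\|\Sigma F^{**}\|_Y\lesssim\|u\|_Y.$$
This holds for every representative $u$ of $f$. So the linear maps $\mathcal E_K:Y/X\to Y$ are uniformly bounded for the original quotient norm.

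For $Q\in\mathcal Q_K$ let $\bar F_Q=\sum_{Q_x=Q}\mathsf p_xF^*_x$. By Jensen's inequality and Proposition 4.1,
$$\sum_Q\big\|[\varphi_Q(\bar F_Q-u)]\big\|_{(K)}^p\lesssim\|u\|_Y^p.$$
Choose representatives of these classes of minimal norm, and multiply them by $\zeta_Q$. We obtain representatives $h_Q$ supported in $2Q$. By the dilated (S3), their sum $h^K$ satisfies $\|h^K\|_{(K)}\lesssim\|u\|_Y$. Thus $h^K$ is bounded in $Y$ and tends to $0$ in $L^p$. It therefore tends to $0$ weakly in $Y$.

The function
$$\mathcal E_Kf-u-h^K=\sum_Q\big(\varphi_Q(\bar F_Q-u)-h_Q\big)$$
lies in $Y$ and is a locally finite sum of elements of $X$. Its products with expanding smooth cut-offs lie in $X$. They converge to it in $Y$, by (S2) and the density of $\mathscr D(\mathbb R^n)$. Hence it lies in $X$.

Since $Y$ is reflexive, we may define $\mathcal Ef$ as the weak limit of $\mathcal E_Kf$ along a fixed free ultrafilter. Then $\mathcal E$ is linear and bounded. Finally $\mathcal Ef-u\in X$, because $X$ is weakly closed. ∎

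**Corollary 5.3.** Let $Y=H^{s,p}(\mathbb R^n)$ with $s\in\mathbb R$, or $Y=F^s_{p,q}(\mathbb R^n)$ with $s\ne0$. The following hold, with norms bounded independently of the sets and subspaces involved.

(i) Every local subspace is the range of a bounded projection. This applies to $Y_\Gamma$ for every closed $\Gamma$, and to $\widetilde Y(\Omega)$ for every open $\Omega$.

(ii) For every open $\Omega$ there is a bounded linear extension operator $Y(\Omega)\to Y$.

(iii) $Y_0(\Omega)$ is complemented in $Y(\Omega)$.

(iv) For every $k\in\mathbb N$ and every $E\subset\mathbb R^n$ there is a bounded linear extension operator $W^{k,p}(\mathbb R^n)|_E\to W^{k,p}(\mathbb R^n)$. Restrictions are understood pointwise if $kp>n$, and quasi-everywhere otherwise.

*Proof.* (i) For $s>0$ use $u\mapsto u-\mathcal E[u]$. For $s<0$, the annihilator of $X$ is a local subspace of $F^{-s}_{p',q'}$. If $\Pi$ projects onto it, then $I-\Pi^*$ projects onto $X$. A local subspace of $L^p$ is invariant under $L^\infty$, so it is the range of multiplication by an indicator function.

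Parts (ii) and (iv) follow because the kernels of the restriction maps are local.

(iii) The preimage of $Y_0(\Omega)$ in $Y$ is local. Extend by (ii), project onto this preimage, and restrict. ∎

**Remark 5.4.** The hypothesis $p>1$ cannot be dropped: the trace of $W^{1,1}$ on a hyperplane has no bounded linear right inverse [15].

## 6 Boundary integral equations on fractal screens

We return to the Hilbert setting. In [4, §4], sound-soft scattering by a fractal screen is obtained as the limit of single-layer equations on prefractals. The sesquilinear form $a_{\rm D}$ is continuous and coercive on $\widetilde H^{-1/2}(B_R)$, with constants $C_a$ and $c_a$, say. To compute the limit one wants a preconditioner that does not deteriorate as the geometry is refined. Multilevel norms for a fixed regular screen are well known [14]. The unfolding of §4.1 gives one that adapts to the screen.

Take $n=2$, $s=1/2$ and $p=q=2$. Then fields are scalar and $c_v=2^{-k_v}\mathsf p_v$. Let $h=2^{-K}$, and let $\mathcal I\subset\mathcal Q_K$ be finite. Let $\square_Q$ be the square of side $h$ centred at $x_Q$, and suppose that the screen $\bigcup_{Q\in\mathcal I}\square_Q$ lies in $B_R$. Let $\mathbf A$ be the Galerkin matrix of $a_{\rm D}$ in the basis $e_Q=h^{-2}1_{\square_Q}$.

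Given $f=(f_Q)_{Q\in\mathcal I}$, put $M_Q=h1_{\mathcal I}(Q)$ on $\mathcal Q_K$. For $Q\in\mathcal Q_k$, $k=K-1,\dots,0$, put
$$M_Q^+=\sum_{Q'}a(Q',Q)M_{Q'},\qquad M_Q=\frac{M_Q^+}{1+2^kM_Q^+},\qquad f_Q=\frac1{M_Q^+}\sum_{Q'}a(Q',Q)M_{Q'}f_{Q'},$$
omitting cubes of zero mass. Define the Hermitian matrix $\mathbf B$ by
$$f^*\mathbf Bf=\sum_{Q\in\mathcal Q_0}M_Q|f_Q|^2+\sum_{k<K}\sum_{Q\in\mathcal Q_k}\sum_{Q'}a(Q',Q)M_{Q'}|f_{Q'}-f_Q|^2.$$
One upward sweep and its adjoint apply $\mathbf B$ in $O(K\,\#\mathcal I)$ operations.

**Theorem 6.1.** With absolute constants,
$$f^*\mathbf Bf\approx\min\big\{\|u\|_{H^{1/2}(\mathbb R^2)}^2:\langle u,e_Q\rangle=f_Q\text{ for all }Q\in\mathcal I\big\}.$$
Consequently the condition number of $\mathbf B^{1/2}\mathbf A\mathbf B^{1/2}$ is at most an absolute constant times $C_a/c_a$, for every $h$ and every such screen.

*Proof.* Minimise $\sum c_v|\nabla F_v|^2$ subject to $F_x=f_{Q_x}$ whenever $Q_x\in\mathcal I$. Given $F_{\hat v}=t$, the least contribution of $T_v$ and the edge above it is $\mathsf p_vM_{Q_v}|t-f_{Q_v}|^2$ plus a constant. This follows by induction from the leaves, completing the square. The constant created at $v$ is
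$$\mathsf p_v\sum_{Q'}a(Q',Q_v)M_{Q'}|f_{Q'}-f_{Q_v}|^2.$$
Since $\sum_{Q_v=Q}\mathsf p_v=1$, the minimum is $f^*\mathbf Bf$.

Given an admissible $u$, take $F^u$ and replace its leaf values by the means $\langle u,e_{Q_x}\rangle$. These means also obey (5.1). So the proof of Lemma 5.1(i) gives $f^*\mathbf Bf\lesssim\|u\|_{H^{1/2}}^2$.

Conversely, let $F$ be the minimising field, and write $u=\Sigma F=\sum_{Q\in\mathcal Q_K}\bar F_Q\varphi_Q$. Then $\bar F_Q=f_Q$ on $\mathcal I$, and $\|u\|_{H^{1/2}}^2\lesssim f^*\mathbf Bf$ by Lemma 5.1(ii). The error $\epsilon_Q=f_Q-\langle u,e_Q\rangle$ is an average of differences of nearby coefficients. By the $L^2$ stability of B-splines, with $\mathbf e_i$ the coordinate vectors,
$$h^2\sum_{Q\in\mathcal I}|\epsilon_Q|^2\lesssim\sum_{i=1}^2\|u(\cdot+h\mathbf e_i)-u\|_{L^2}^2\lesssim h\|u\|_{H^{1/2}}^2.$$
Correct the errors by adding rescaled bumps supported in the squares $\square_Q$. Their sum $r$ satisfies
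$$\|r\|_{H^{1/2}}^2\le\|r\|_{L^2}\|r\|_{H^1}\lesssim h\sum|\epsilon_Q|^2.$$
This proves the equivalence.

The minimum in the statement equals $f^*\mathbf G^{-1}f$, where $\mathbf G$ is the Gram matrix of the $e_Q$ in $H^{-1/2}(\mathbb R^2)$. The matrix $\mathbf G^{-1/2}\mathbf A\mathbf G^{-1/2}$ has condition number at most $C_a/c_a$, and the last assertion follows. ∎

## References

[1] D. R. Adams and L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[2] Z. Benzaid and D. A. Lutz, Asymptotic representation of solutions of perturbed systems of linear difference equations, *Stud. Appl. Math.* 77 (1987).

[3] J. Carruth and A. Israel, The Sobolev extension problem on trees and in the plane, preprint, 2024.

[4] S. N. Chandler-Wilde, D. P. Hewett and A. Moiola, Sobolev spaces on non-Lipschitz subsets of $\mathbb R^n$ with application to boundary integral equations on fractal screens, arXiv:1607.01994.

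[5] G. Del Nin and B. Wu, Approximation of divergence-free vector fields vanishing on rough planar sets, arXiv:2409.09880.

[6] C. Fefferman, $C^m$ extension by linear operators, *Ann. of Math.* 166 (2007).

[7] C. Fefferman, A. Israel and G. K. Luli, Sobolev extension by linear operators, *J. Amer. Math. Soc.* 27 (2014).

[8] C. Fefferman and B. Klartag, Linear extension operators for Sobolev spaces on radially symmetric binary trees, *Adv. Nonlinear Stud.* 23 (2023).

[9] M. Frazier and B. Jawerth, A discrete transform and decompositions of distribution spaces, *J. Funct. Anal.* 93 (1990).

[10] A. Israel, A bounded linear extension operator for $L^{2,p}(\mathbb R^2)$, *Ann. of Math.* 178 (2013).

[11] P. W. Jones, Quasiconformal mappings and extendability of functions in Sobolev spaces, *Acta Math.* 147 (1981).

[12] A. Jonsson and H. Wallin, *Function Spaces on Subsets of $\mathbb R^n$*, Harwood, 1984.

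[13] J. R. Lee and A. Naor, Extending Lipschitz functions via random metric partitions, *Invent. Math.* 160 (2005).

[14] P. Oswald, Multilevel norms for $H^{-1/2}$, *Computing* 61 (1998).

[15] J. Peetre, A counterexample connected with Gagliardo's trace theorem, *Comment. Math.*, Special Issue 2 (1979).

[16] V. S. Rychkov, Linear extension operators for restrictions of function spaces to irregular open sets, *Studia Math.* 140 (2000).

[17] P. Shvartsman, Sobolev $W^1_p$-spaces on closed subsets of $\mathbb R^n$, *Adv. Math.* 220 (2009).

[18] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.

[19] H. Triebel, *Theory of Function Spaces II*, Birkhäuser, 1992.

[20] H. Triebel, *Fractals and Spectra*, Birkhäuser, 1997.

[21] A. I. Tyulenev, Almost sharp descriptions of traces of Sobolev $W^1_p(\mathbb R^n)$-spaces to arbitrary compact subsets of $\mathbb R^n$. The case $p\in(1,n]$, preprint, 2021.

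[22] S. K. Vodop'yanov and A. I. Tyulenev, Sobolev $W^1_p$-spaces on $d$-thick closed subsets of $\mathbb R^n$, *Sb. Math.* 211 (2020).

[23] A. Wannebo, Hardy inequalities, *Proc. Amer. Math. Soc.* 109 (1990).
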